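\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\pt}[1]{\langle #1\rangle}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\wt}{wt}

\title{Frames, shadows and strict concavity for common subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent random words of lengths $n$ and $\rho n$ over $k$ letters have a longest common subsequence of expected length $\gamma(\rho)n+o(n)$.
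The function $\gamma$ is concave, and $\gamma(1)$ is the Chv\'atal--Sankoff constant.
If one word is made periodic, the corresponding function is piecewise linear, with corners at the speeds of the Bukh--Cox frogs.
We prove that for two random words $\gamma$ is strictly concave on $[1/k,k]$, for every $k\geq2$ and every distribution of the letters.
This interval cannot be enlarged.
The theorem answers a question of Amsalu, Houdr\'e and Matzinger, and it implies that all optimal alignments stay within $o(n)$ of the diagonal.
The proof carries a hypothetical linear piece of $\gamma$ down through many scales, until it forces exact ties between alignments which random words cannot sustain.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be an alphabet of $k\geq2$ letters.
Given two words over $\Sigma$, a \emph{common subsequence} is a word that can be obtained from each of them by erasing letters, and $\LCS$ denotes the greatest length of one.
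An \emph{optimal alignment} is the set of pairs of positions matched by an occurrence of a longest common subsequence in the two words.

Fix a probability measure $\nu$ on $\Sigma$ which gives positive mass to every letter, and let $X_i,Y_j$ ($i,j\in\Z$) be independent letters with law $\nu$.
The superadditivity argument of Chv\'atal and Sankoff~\cite{CS} shows that the \emph{mean curve}
\[
    \gamma(\rho)=\lim_{n\to\infty}\frac1n\,\E\LCS\bigl(X_1\cdots X_n,\ Y_1\cdots Y_{\lfloor\rho n\rfloor}\bigr)
\]
exists and is concave.
For uniform $\nu$, the Chv\'atal--Sankoff constant $\gamma(1)$ has been bounded numerically~\cite{Lueker} and determined asymptotically as $k\to\infty$~\cite{KLM}, and Alexander~\cite{Alexander} bounded the rate of convergence to it.

The shape of the curve controls the geometry of optimal alignments.
If $\gamma$ were linear near $1$, an alignment of two words of equal length could make detours of linear size at no first-order cost.
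Amsalu, Houdr\'e and Matzinger~\cite{AHM} observed strict concavity near $1$ in simulations and left its proof open.
Houdr\'e and Matzinger~\cite{HM} raised the question again, and showed that optimal alignments converge to the diagonal if the answer is positive.

The curve is far better understood when one word is periodic.
Let $W^{(n)}$ consist of the first $n$ letters of $WWW\cdots$, and call $W$ \emph{irreducible} if it is not a power of a shorter word.

\begin{theorem}[Bukh--Cox~\cite{BC}]\label{frogs}
Let $\nu$ be uniform and let $W\in\Sigma^\ell$ be irreducible.
If $s_1,\dots,s_\ell$ are the speeds in the frog dynamics associated with $W$, then for every $\rho\geq0$,
\[
    \gamma_W(\rho):=\lim_{n\to\infty}\frac1n\,\E\LCS\bigl(X_1\cdots X_n,\ W^{(\lfloor\rho n\rfloor)}\bigr)=\rho-\frac1\ell\sum_{i=1}^\ell\max\{\rho-s_i,0\}.
\]
\end{theorem}

The speeds were computed for $W=12\cdots k$ in~\cite{BC}, and for $W=12\cdots kk\cdots21$ by Briggs, Parker, Schwieder and Wells~\cite{BPSW}.
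Both papers study periodic words as a tractable stand-in for random ones.
Every $\gamma_W$ is piecewise linear.
Our main result says that for two random words only the two trivial linear pieces remain.

\begin{theorem}\label{main}
For every $k\geq2$ and every $\nu$, the mean curve $\gamma$ is strictly concave on $[1/k,k]$.
Outside this interval, $\gamma(\rho)=\min\{1,\rho\}$.
\end{theorem}

The first consequence makes the conclusion of Houdr\'e and Matzinger unconditional.

\begin{corollary}\label{diagonal}
Fix $\rho\in(1/k,k)$ and $\varepsilon>0$.
With probability $1-e^{-\Omega(n)}$, every pair $(i,j)$ in every optimal alignment of $X_1\cdots X_n$ and $Y_1\cdots Y_{\lfloor\rho n\rfloor}$ satisfies $|j-\rho i|\leq\varepsilon n$.
\end{corollary}

The second says that the frog speeds of a typical long word leave no gaps.

\begin{corollary}\label{nogaps}
Let $\nu$ be uniform and fix $1/k\leq a<b\leq k$.
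There is $c>0$ such that, for a $1-o(1)$ fraction of the words $W\in\Sigma^\ell$ as $\ell\to\infty$, at least $c\ell$ frogs have speed in $(a,b)$.
\end{corollary}

Theorem~\ref{main} is the counterpart for words of the strict convexity problem for percolation limit shapes; see~\cite{ADH}.
Recent preprints establish strict convexity for planar first-passage percolation with exponential weights~\cite{OpenAI} and differentiability for planar last-passage percolation with general weights~\cite{JRS}.
These concern independent weights, and we do not use them.
Here the weights take only the values $0$ and $1$, and a single letter affects an entire row or column of them.
Both features call for care, since atoms~\cite{DL} and dependence~\cite{HaM} can each create flat edges.
Our proof is qualitative. It gives no power-law bound on the curvature, and it does not address the error term of order $n^{1/3}$ conjectured in~\cite{BC}.

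In Section~\ref{sec:prelim}, we translate alignments into lattice paths and dispose of the two trivial pieces.
In Section~\ref{sec:frames}, which is the heart of the paper, we show that any further linear piece would produce large grids of paths that are all tied with one another.
In Section~\ref{sec:end}, we show that random words do not behave this way, and then deduce the corollaries.

\subsection{Notation}
For $x\in\mathbb R^2$ we write $x=(x_1,x_2)$ and $|x|=|x_1|+|x_2|$, and we order points coordinatewise.
A \emph{dyadic interval} is a real interval $[a2^b,(a+1)2^b)$ with $a,b\in\Z_{\geq0}$.
One of length $m$ is called an \emph{$m$-interval}.
The letters $C,c$ denote positive constants which may change from line to line.
They depend only on $\nu$ and on the linear piece fixed in Section~\ref{sec:ends}.
A constant that depends also on the parameter $K$ of Section~\ref{sec:shadows} is written $C_K$.

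\section{Preliminaries}\label{sec:prelim}

Join each $x\in\Z^2$ by directed edges to $x+(1,0)$, $x+(0,1)$ and $x+(1,1)$.
The diagonal edge ending at $(i,j)$ has weight $1$ if $X_i=Y_j$, and every other edge has weight $0$.
All paths are directed, and $\wt(P)$ is the total weight of $P$.
The graph is planar, so paths that cross share a vertex.
For $u\leq v$, let $L(u,v)$ be the largest weight of a path from $u$ to $v$, and call a path attaining it a \emph{geodesic}.
Then
\[
    L(u,v)=\LCS(X_{u_1+1}\cdots X_{v_1},\ Y_{u_2+1}\cdots Y_{v_2}).
\]
For $x\geq0$ set $g(x)=\lim_n\E L(0,\lfloor nx\rfloor)/n$, so that $\gamma(\rho)=g(1,\rho)$.
The function $g$ is symmetric, concave, Lipschitz and positively homogeneous, and $\E L(0,v)\leq g(v)$.

We use two classical inequalities.
\emph{McDiarmid's inequality}~\cite{McD} says that if $F$ is a function of $n$ independent variables, each of which can change it by at most $1$, then $\PP(F-\E F\geq t)\leq e^{-2t^2/n}$.
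\emph{Wiener's maximal inequality}~\cite{Wiener} concerns a stationary non-negative field $b$ on $\Z^2$ and a fixed norm.
It says that the probability that $b$ has average greater than $t$ on some ball centered at $0$ is at most $C\,\E b(0)/t$.

\subsection{Concentration}
The following is Alexander's estimate~\cite{Alexander}, in the form we need for words of unequal lengths.

\begin{lemma}\label{shape}\leavevmode
\begin{enumerate}
\item Let $1\leq h<H$ be integers. With probability at least $1-e^{-n}$, every integer sequence $0\leq j_0\leq\dots\leq j_n\leq Hn$ satisfies
\[
    \sum_{i=0}^{n-1}L\bigl((ih,j_i),(ih+h,j_{i+1})\bigr)\leq\sum_{i=0}^{n-1}\E L\bigl(0,(h,j_{i+1}-j_i)\bigr)+Cn\sqrt{H\log H}.
\]
\item If $n$ is large, $v\geq0$ and $|v|\leq n$, then $\PP\bigl(|L(0,v)-g(v)|>n^{2/3}\bigr)\leq e^{-cn^{1/3}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $H^{Cn}$ sequences, and each sum involves at most $2Hn$ letters.
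McDiarmid's inequality and a union bound give the first part.

For $j\geq1$, a path from $(0,0)$ to $(h,j+1)$ meets every path from $(0,1)$ to $(h,j)$.
Exchanging their tails and taking expectations shows that $j\mapsto\E L(0,(h,j))$ is concave.
If $v=(h,j)$ with $h,j\geq1$, then $L(0,nv)$ is one of the sums above, with $H=|v|$, $j_0=0$ and $j_n=nj$.
Applying concavity and letting $n\to\infty$ gives $g(v)\leq\E L(0,v)+C\sqrt{|v|\log|v|}$.
The second part, which is trivial on the axes, now follows from McDiarmid's inequality.
\end{proof}

\subsection{The ends of the curve}\label{sec:ends}

\begin{lemma}\label{ends}
We have $\gamma(\rho)<\min\{1,\rho\}$ for $1/k<\rho<k$, and $\gamma(\rho)=\min\{1,\rho\}$ otherwise.
Moreover, $\gamma(1)>2/(k+1)$.
\end{lemma}
\begin{proof}
Embed $X$ greedily into $Y$.
The waiting times are i.i.d.\ with mean $\sum_a\nu(a)/\nu(a)=k$, so $\gamma(\rho)=1$ for $\rho\geq k$.
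If $\rho<k$ and $\varepsilon$ is small, the subsequence of $X_1\cdots X_n$ on any given $n-\lfloor\varepsilon n\rfloor$ positions embeds into $Y_1\cdots Y_{\lfloor\rho n\rfloor}$ with exponentially small probability, at a rate bounded below independently of $\varepsilon$.
A union bound over the positions gives $\gamma(\rho)<1$.
The identity $\gamma(\rho)=\rho\gamma(1/\rho)$ completes the proof of the first statement.

Next, read the two words in rounds.
In each round, read one letter of $X$ and read $Y$ until that letter appears; then read one more letter of $Y$ and read $X$ until that letter appears.
The rounds are i.i.d., and each consumes a pair of blocks of mean length $k+1$ with $\LCS$ at least $2$.
For letters $a\neq b$, the blocks are $abba$ and $bbaa$ with positive probability, and these have $\LCS$ equal to $3$.
Hence $(k+1)\gamma(1)>2$.
\end{proof}

\emph{Until the end of Section~\ref{sec:proof}, we assume that Theorem~\ref{main} is false.}
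Then $\gamma$ is affine on some subinterval of $[1/k,k]$ of positive length.
Let $[\alpha,\beta]$ be the maximal interval containing it on which $\gamma$ is affine.
By Lemma~\ref{ends}, $[\alpha,\beta]\subseteq[1/k,k]$.
The inclusion is proper, because the chord of $\gamma$ over $[1/k,k]$ has value $2/(k+1)$ at $1$.
Thus
\begin{equation}\label{slack}
    \gamma(\theta)<\min\{1,\theta\}\quad\text{for at least one }\theta\in\{\alpha,\beta\}.
\end{equation}
Let $\lambda$ be the linear functional with $\lambda(1,\rho)=\gamma(\rho)$ on $[\alpha,\beta]$, and put $D(\rho)=\lambda(1,\rho)-\gamma(\rho)$.
The function $D$ is convex and non-negative, and it vanishes exactly on $[\alpha,\beta]$.
We use coordinates adapted to this piece:
\[
    \pt{a,b}=a(1,\alpha)+b(1,\beta),\qquad\|\pt{a,b}\|=\max\{|a|,|b|\},\qquad Q(z,r)=\{x\in\Z^2:\|x-z\|\leq r\}.
\]
Distances are measured in this norm.
Since $\gamma$ is non-decreasing and $\beta<\infty$, we have $\lambda(0,1)>0$.
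So $g\leq\lambda$ on the whole quadrant, with equality exactly on the cone $\{\pt{a,b}:a,b\geq0\}$.

\section{Frames and shadows}\label{sec:frames}

To compare paths with different endpoints we use the dual variables of the heaviest-path problem.
They are a finite-volume version of the cocycles in~\cite{GRS}.

\begin{defn}[Potential]
A \emph{potential} on $Q\subseteq\Z^2$ is a function $B\colon Q\to\mathbb R$ such that $B(y)-B(x)$ is at least the weight of $xy$ for each edge $xy$ inside $Q$.
The \emph{cost} of a path $P\subseteq Q$ from $x$ to $y$ is
\[
    c_B(P)=B(y)-B(x)-\wt(P).
\]
\end{defn}

Cost is a sum of non-negative contributions from the edges.
Potentials exist; $B(x)=x_1$ is one.

We say that a path \emph{follows} a segment \emph{within $r$} if it stays within distance $r$ of the segment, and its first and last vertices are within $r$ of the segment's lower and upper ends.
We write $y\pm a$ for the segment from $y-a$ to $y+a$.
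Once $r\geq C$, every segment of slope $\alpha$ or $\beta$ is followed within $r$ by some path.

\begin{defn}[Frame]
A \emph{frame} at $(z,m)$ consists of eight paths $H_i,V_i$, indexed by $i\in\{\pm10,\pm30\}$, such that
\begin{itemize}
\item $H_i$ follows $(z+m\pt{0,i})\pm40m(1,\alpha)$ within $m$, and
\item $V_i$ follows $(z+m\pt{i,0})\pm40m(1,\beta)$ within $m$.
\end{itemize}
Its cost is the sum of the costs of its paths.
Let $\tau_m(z)$ be the minimum of $c_B(F)$ over all potentials $B$ on $Q(z,50m)$ and all frames $F$ at $(z,m)$.
\end{defn}

The minimum is attained, as it is the least value of finitely many linear programs.
By planarity, $V_i$ and $H_j$ share a vertex within $m$ of $z+m\pt{i,j}$.
Weights are integers, so in a frame of cost less than $1$ any two routes with the same endpoints are exactly tied.
This section is devoted to the following statement.

\begin{theorem}\label{tight}
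Under the standing assumption, $\PP(\tau_m(0)<1)\to1$ as $m\to\infty$ along some sequence of powers of two.
\end{theorem}

Here is the idea.
Take geodesics of length about $N$ with slopes close to $\alpha$ and $\beta$, which we call highways.
Since $g=\lambda$ in both directions, there are potentials on very large boxes for which both highways cost about $N^{-1/3}$ per step.
The highways are nearly straight, and a straight path has almost no freedom to select the environments that it visits.
Since the highways are cheap, there must be cheap paths of both slopes near \emph{typical} points.
These assemble into cheap frames at a somewhat smaller scale.
The frames allow us to replace the potentials by ones that depend only on smaller boxes, while the highways remain cheap.
We can then repeat the argument.
The cost per step grows very slowly, so at scale $N^{1/5}$ a whole frame costs less than $1$.

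Each repetition forces us to discard a small part of the highways, and the number of repetitions is of order $\log N$.
Most of the work goes into making these losses summable.

\subsection{Changing the potential}

\begin{lemma}\label{compare}
Let $B,B'$ be potentials on $Q(z,50m)$ and let $F,F'$ be frames at $(z,m)$.
Suppose that $P$ follows $x\pm40m(1,\theta)$ within $m$, where $\|x-z\|\leq3m$ and $\theta\in\{\alpha,\beta\}$.
Let $P_0$ be the part of $P$ whose first coordinates differ from $z_1$ by at most $20m$. Then
\[
    c_{B'}(P_0)\leq c_B(P)+c_B(F)+c_{B'}(F').
\]
\end{lemma}
\begin{proof}
The two cases are symmetric, so take $\theta=\alpha$, and put $z=0$.
Form a route $\Gamma$ that starts at a common vertex of $H'_{-30}$ and $V_{-30}$, runs along $V_{-30}$, then $P$, then $V_{30}$, and stops on $H'_{30}$.
Form a route $\Gamma'$ with the same endpoints along $H'_{-30}$, then $V'_{10}$, then $H'_{30}$.
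Their endpoints and junctions lie within $m$ of $m$ times
\[
    \pt{-30,-30},\ \pt{-30,h},\ \pt{30,h},\ \pt{30,30}
    \quad\text{and}\quad
    \pt{-30,-30},\ \pt{10,-30},\ \pt{10,30},\ \pt{30,30},
\]
respectively, where $|h|\leq3$.
The first coordinate of $\pt{a,b}$ is $a+b$, and it increases by more than $4$ at each step of either list.
So both routes are directed paths, and $P_0\subseteq\Gamma$.
Since the endpoints agree,
\[
    c_{B'}(\Gamma)-c_{B'}(\Gamma')=\wt(\Gamma')-\wt(\Gamma)=c_B(\Gamma)-c_B(\Gamma')\leq c_B(P)+c_B(F).
\]
Finally, $c_{B'}(\Gamma')\leq c_{B'}(F')$.
\end{proof}

\subsection{The two highways}

For small $\eta>0$, let $\alpha_\eta<\alpha$ and $\beta_\eta>\beta$ be the two solutions of $D=\eta$.
Put
\[
    \omega(N)=(\beta_{N^{-1/30}}-\beta_{N^{-1/3}})+(\alpha_{N^{-1/3}}-\alpha_{N^{-1/30}}).
\]
For $N_i=2^{10^i}$ the sum $\sum_i\omega(N_i)$ telescopes and so converges.
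Hence $\liminf_i i\,\omega(N_i)=0$.
From now on, $N$ tends to infinity along a subsequence of the $N_i$ on which
\begin{equation}\label{omega}
    \omega(N)=o(1/\log\log N).
\end{equation}
Let $\cG$ be the event that $|L(u,v)-g(v-u)|\leq\max\{|v-u|,N^{1/6}\}^{2/3}$ for all $u\leq v$ in $[-2kN,2kN]^2$.
By Lemma~\ref{shape}, $\PP(\cG)\to1$.

For each $\theta\in\{\alpha,\beta\}$, the \emph{highway} $\pi$ is a geodesic from $0$ to $(N,\lfloor\theta_{N^{-1/3}}N\rfloor)$, chosen by a fixed rule.
We treat the two highways in parallel and usually omit $\theta$ from the notation.
For an integer $0\leq t<N$, let $\pi(t)$ be the first vertex of $\pi$ with first coordinate $t$, and let $\pi(N)$ be the last vertex of $\pi$.
Write $\pi[s,t]$ for the subpath from $\pi(s)$ to $\pi(t)$.
On $\cG$ we have $\wt(\pi)\geq\lambda(\pi(N))-CN^{2/3}$.
Subtracting upper bounds for the weights of $\pi[0,s]$ and $\pi[t,N]$ gives
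\begin{equation}\label{heavy}
    \wt(\pi[s,t])\geq\lambda(\pi(t)-\pi(s))-CN^{2/3}.
\end{equation}

For $I=[s,t)$, let $\rho(I)$ be the slope of $\pi(t)-\pi(s)$.
We would like the changes in slope from one scale to the next to be absolutely summable.
This may fail around a uniformly random time.
Following an idea from Bourgain's theorem on radial variation~\cite{Bourgain}, we bias the time so that fluctuations produce a drift, and then bound the drift.

Let $\Lambda$ be the power of two in $[\log^4N,2\log^4N)$, put $\ell_j=N\Lambda^{-j}$, and let $j_*$ be the largest $j$ with $\ell_j\geq N^{1/6}$.
For an $\ell_j$-interval $I$, let $\sigma_d(I)$ be the average of $|\rho(I')-\rho(I)|$ over the $\ell_{j+d}$-intervals $I'\subseteq I$.
Given the words, choose intervals $[0,N)=I_0\supset I_1\supset\dots\supset I_{j_*}$ as follows.
For each $\ell_{j+1}$-interval $I'\subset I_j$, let $s(I')$ be the sign of $\rho(I')-\rho(I_j)$ if $\theta=\beta$, and the opposite sign if $\theta=\alpha$.
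With $\bar s$ the average of these signs, take $I_{j+1}=I'$ with probability
\begin{equation}\label{bias}
    \frac1\Lambda\Bigl(1+\frac{s(I')-\bar s}4\Bigr)\in\Bigl[\frac1{2\Lambda},\frac2\Lambda\Bigr].
\end{equation}
Put $c_0=\min\{\alpha,\beta-\alpha\}/1000$.
Let $\mu_j$ be the joint law of the words and a uniform point $t\in I_j$, restricted to the event that $\cG$ holds and $|\rho(I_i)-\theta|\leq c_0$ for all $i\leq j$.
We do not renormalize, so the marginal of $\mu_j$ on the words is at most $\PP$.

\begin{lemma}\label{biased}
For each highway, the following hold.
\begin{enumerate}
\item Every $\mu_j$ has total mass $1-o(1)$, uniformly in $j$.
\item $\sum_{j\leq j_*-3}\int\sigma_3(I_j)\,d\mu_j=o(1/\log\log N)$.
\item $\mu_{j+1}\leq2\mu_j$. Moreover, if $S$ is a union of $\ell_{j+3}$-intervals determined by the words, then $\mu_{j'}(t\in S)\leq8\mu_j(t\in S)$ for all $j'\geq j$.
\end{enumerate}
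\end{lemma}
\begin{proof}
We take $\theta=\beta$; the other case is the same with signs reversed.
Fix words in $\cG$, so that expectations refer only to the choice of intervals.
Cut $\pi$ along the $\ell_{j_*}$-intervals $I$, and let $v_I$ be the displacement over $I$.
By~\eqref{heavy},
\[
    \sum_I\ell_{j_*}D(\rho(I))=\lambda(\pi(N))-\sum_Ig(v_I)\leq CN^{2/3}+\sum_I|v_I|^{2/3}\leq CN\ell_{j_*}^{-1/3}.
\]
So the average of $D(\rho(I))$ is at most $CN^{-1/18}$.
The bias increases this by a factor of at most $2^{j_*}=N^{o(1)}$.
For small $\eta$, convexity of $D$ gives $\rho\leq\beta_\eta+D(\rho)/\eta$ for all $\rho\geq0$.
Taking $\eta=N^{-1/30}$, we find $\E\rho(I_{j_*})\leq\beta_{N^{-1/30}}+N^{-1/50}$.

On the other hand, \eqref{bias} gives $\E[\rho(I_{j+1})\mid I_j]=\rho(I_j)+\sigma_1(I_j)/4$.
Therefore, by~\eqref{omega},
\[
    \sum_{j<j_*}\E\sigma_1(I_j)=4\bigl(\E\rho(I_{j_*})-\rho(I_0)\bigr)\leq4\omega(N)+8N^{-1/50}=o(1/\log\log N).
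\]
The first part follows by Markov's inequality, because $\E|\rho(I_{j+1})-\rho(I_j)|\leq2\E\sigma_1(I_j)$ and $\rho(I_0)\to\theta$.
The second follows because the triangle inequality and~\eqref{bias} give
\[
    \E\sigma_3(I_j)\leq\E\sigma_1(I_j)+2\E\sigma_1(I_{j+1})+4\E\sigma_1(I_{j+2}).
\]
Finally, $\mu_{j+1}\leq2\mu_j$ is immediate from~\eqref{bias}.
For $j'\geq j+3$, the event $t\in S$ is the event $I_{j+3}\subseteq S$, so its measure does not increase with $j'$.
\end{proof}

\subsection{A highway sees typical environments}\label{sec:shadows}

Let $K$ be a large power of $8$, which will be fixed before $N\to\infty$.
For a power of two $m\leq\ell_1$, define $j(m)$ by $\ell_{j(m)+2}<m\leq\ell_{j(m)+1}$.
In this subsection and the next, $N^{1/5}\leq m\leq\ell_1$, and we write
\[
    \ell=\ell_{j(m)},\qquad\mu=\mu_{j(m)},\qquad w=m/K,\qquad
    \xi_m=\frac1{\log^2N}+\sum_{\theta\in\{\alpha,\beta\}}\int\sigma_3(I_{j(m)})\,d\mu.
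\]
Since $w\geq\ell_{j(m)+3}$, the average of $|\rho(I')-\rho(I)|$ over the $w$-intervals $I'$ in an $\ell$-interval $I$ is at most $\sigma_3(I)$.
Each value of $j(m)$ is taken by $O(\log\log N)$ powers of two.
Hence Lemma~\ref{biased} gives
\begin{equation}\label{summable}
    \sum_m\xi_m=o(1).
\end{equation}

\begin{defn}[Local set]
A random set $T\subseteq\Z^2$ is \emph{local} if the event $y\in T$ is decided from the letters $X_{y_1+i},Y_{y_2+i}$ with $|i|\leq200km$, by a rule that does not depend on $y$.
\end{defn}

These letters determine all weights in $Q(y,52m)$.
Call two points \emph{separated} if they differ by more than $400km$ in \emph{both} coordinates.
For pairwise separated points $y$, the events $y\in T$ are mutually independent.

\begin{defn}[Discard family]
A \emph{discard family} at scale $m$ is a family $\cD$ of dyadic intervals of length at least $m$, determined by the words.
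A time is \emph{discarded} if it lies in a member of $\cD$, and \emph{kept} otherwise.
The \emph{fragmentation} of $\cD$ is
\[
    \varphi(\cD)=\int\sum_{J\in\cD:\ t\in J}\frac m{|J|}\,d\mu_{j(m)}.
\]
\end{defn}

The exact position of a highway is strongly correlated with the nearby letters.
We replace it by a coarser version, its \emph{shadow}.

\begin{lemma}\label{shadow}
For each highway there are points $y_t\in\Z^2$, $t\in[0,N)$, determined by the words and constant on $w$-intervals, such that $|y_t-\pi(t)|\leq2w$ whenever $w$ divides $t$, and such that the following hold for every local set $T$, with $q=\PP(0\in T)$.
\begin{enumerate}
\item $\mu(y_t\in T)\leq Cq+C_K\xi_m$.
\item If $\cD$ is a discard family with $\mu(t\text{ is discarded})\leq1/100$, then
\[
    q\leq C\mu(y_t\in T\text{ and $t$ is kept})+C\varphi(\cD)+C_K\xi_m.
\]
\end{enumerate}
\end{lemma}

It is essential that $C$ does not depend on $K$ and that no logarithms are lost.
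The counting below is modeled on that for greedy lattice animals~\cite{CGGK,Martin}.

\begin{proof}
Let $M$ be the power of two in $[1000k^2m,2000k^2m)$, and put $n=\ell/M$.
Fix an $\ell$-interval $I=[t_*,t_*+\ell)$ and a multiple $a$ of $w$ in $[0,M)$.
We define the shadow at the times $t_s=t_*+a+sM$, $0\leq s<n$.
Let $p(t)=\pi(t_*)_2+\rho(I)(t-t_*)$ be the chord, and let $d_s=\pi(t_s)_2-p(t_s)$.
If $s\geq1$ and $|d_s-wo_{s-1}|\leq w$, put $o_s=o_{s-1}$.
Otherwise let $o_s$ be an integer nearest to $d_s/w$.
Set
\[
    y_{t_s}=\bigl(t_s,\ \lfloor p(t_s)\rfloor+wo_s\bigr).
\]
Between consecutive resets of the offset, $d_s$ moves by some $x>w/2$, and the offset then moves by at most $x/w+1\leq3x/w$.
Hence
\begin{equation}\label{jumps}
    \Delta:=\sum_s|o_s-o_{s-1}|\leq\frac3w\sum_s|d_s-d_{s-1}|\leq\frac{3\ell}w\sigma_3(I)\leq C_K\,n\,\sigma_3(I).
\end{equation}

Only intervals with $|\rho(I)-\theta|\leq c_0$ matter under $\mu$, so assume this.
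Call $s$ \emph{steady} if $s\geq1$ and $o_s=o_{s-1}$.
All but at most $\Delta+1$ indices are steady.
If $s$ is steady, then since $\pi$ is monotone, the second coordinate of $y_{t_s}$ exceeds all the earlier ones by at least $\rho(I)M-5w>400km$.
So the steady points are pairwise separated.

The data $I,a,p,o_0$ take $N^{O(1)}$ values.
For each value and each integer $b\in[\log^2N,n]$, we now exclude two events of probability at most $e^{-b}$.
Their union has probability at most $1/N$, which is absorbed in $\xi_m$.
Below, $A$ is a large absolute integer constant.
We use that there are at most $C^b$ integer sequences with a given first term whose length and total variation are $O(b)$.

\emph{Upper count.}
Let $b=\lceil qn+\Delta+\log^2N\rceil$.
We claim that at most $Cb$ indices have $y_{t_s}\in T$, and we may assume $b\leq n$.
Split the indices into at most $b$ blocks of length at most $2n/b$, and record the least and greatest offset on each block.
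There are at most $C^b$ possible records.
A record specifies at most $(2n/b)(b+\Delta)\leq4n$ points, among which are all the $y_{t_s}$.
The probability that some $Ab$ pairwise separated points among these lie in $T$ is at most $(4nq)^{Ab}/(Ab)!\leq(4e/A)^{Ab}$.
So we may exclude this for all records, and the claim follows.
Divide by $n$, use~\eqref{jumps} and $n\geq c\log^4N$, average over $a$, and integrate against $\mu$.
This proves the first part.

\emph{Lower count.}
Assume $q>0$, and suppose that at most a quarter of $I$ is discarded.
By Markov's inequality, this event has $\mu$-measure at least $1/2$.
Let $r(I)$ be the number of members of $\cD$ inside $I$, and note that $\int r(I)\,d\mu\leq Cn\,\varphi(\cD)$.
Take $b=\lfloor n/\lceil A/q\rceil\rfloor$ consecutive time blocks in $I$, each of length $\lceil A/q\rceil M$.
Call a block \emph{clean} if it is entirely kept and all its indices are steady.
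At most $(b+1)/4$ blocks are entirely discarded, and at most $2r(I)$ are partly discarded.
So if $b\geq100(\Delta+r(I)+\log^2N)$, then at least $b/2$ blocks are clean.

Suppose that at least $b/4$ clean blocks have no shadow point $y_{t_s}$ in $T$.
Record these blocks and their offsets; there are at most $C^b$ possible records.
A record that can arise specifies at least $Ab/(4q)$ pairwise separated points, and they all avoid $T$ with probability at most $e^{-Ab/4}$.
So we may exclude this too.
Thus, whatever the size of $b$, the number of kept times $t_s$ with $y_{t_s}\in T$ is at least
\[
    b/4-25\bigl(\Delta+r(I)+\log^2N\bigr)\geq cqn-C\bigl(\Delta+r(I)+\log^2N\bigr).
\]
Dividing by $n$, averaging and integrating as before proves the second part.
\end{proof}

We will apply the lemma to level sets, and convert the resulting tail bounds into bounds on means as follows.

\begin{observation}\label{truncate}
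Let $U,U'\geq0$ be functions on spaces with finite measures $\mu,\mu'$, and let $\zeta>0$.
If $\mu(U>u)\leq C\mu'(U'>u)+\zeta$ for all $u\geq0$, then there is $u_*\geq0$ with
\[
    \mu(U>u_*)\leq2\zeta\qquad\text{and}\qquad\int\min\{U,u_*\}\,d\mu\leq2C\int U'\,d\mu'.
\]
\end{observation}
Indeed, take the least $u_*$ satisfying the first inequality.
Then $\mu(U>u)\leq2C\mu'(U'>u)$ for $u<u_*$, and we integrate over $u$.

\subsection{Descending through the scales}

\begin{defn}[State]
A \emph{state} at scale $m$ consists of a discard family for each highway, together with a translation-invariant rule that assigns to each $z\in\Z^2$ a potential $B_z$ on $Q(z,50m)$, using only the weights in that box.
For an $m$-interval $J=[s,s+m)$, put
\[
    Z(J)=\max\bigl\{c_{B_z}(\pi[s-m,s+2m]):z\in Q(\pi(s),3m)\bigr\}
\]
if this subpath is defined and lies in $Q(\pi(s),10m)$, and put $Z(J)=0$ otherwise.
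With $J_t$ the $m$-interval containing $t$, the \emph{cost rate} and \emph{fragmentation} of the state are
\[
    \delta=\sum_\theta\frac1m\int_{t\text{ kept}}Z(J_t)\,d\mu_{j(m)},\qquad\varphi=\sum_\theta\varphi(\cD).
\]
\end{defn}

The two highways share the same potentials.

\begin{lemma}\label{step}
Let $K$ be large enough.
Consider a state at scale $m\geq N^{1/5}$ in which the discarded times of each highway have $\mu$-measure at most $1/100$.
Then there is a power of two $r\in[K^{-2/3}m,K^{-1/3}m]$ and a state at scale $r$, whose discard families extend the old ones, such that:
\begin{enumerate}
\item its cost rate is at most $(m/r)^{1/100}\delta$;
\item its fragmentation is at most $\varphi/2+C_K\xi_m$;
\item the newly discarded times have $\mu$-measure at most $C\varphi+C_K\xi_m$;
\item $\PP(\tau_r(0)\geq1)\leq C\varphi+C_K\xi_m+C_Kr\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
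Until it is chosen in Step~4, $r$ ranges over all powers of two in the stated interval.
Note that $w\leq K^{-1/3}r$.

\medskip\noindent\textbf{Step 1: straight intervals.}
Call $J=[s,s+m)$ \emph{straight} if $[s-m,s+2m)\subseteq[0,N)$ and every $w$-interval in $[s-m,s+2m)$ has slope within $2c_0$ of $\theta$.
Within an $\ell$-interval $I$ with $|\rho(I)-\theta|\leq c_0$, the proportion of non-straight $m$-intervals is at most $2m/\ell+3K\sigma_3(I)/c_0$.
So their $\mu$-measure is at most $C_K\xi_m$.

On a straight $J$, for multiples $t,t'$ of $w$ in $[s-m,s+2m]$,
\[
    \|\pi(t')-\pi(t)-(t'-t)(1,\theta)\|\leq|t'-t|/500,
\]
and the intermediate vertices are within $Cw$ of these points.
For large $K$, it follows that $\pi[s-m,s+2m]\subseteq Q(\pi(s),3m)$.
It also follows that for every multiple $t\in J$ of $w$,
\begin{equation}\label{follows}
    \pi[t-40r,t+40r]\text{ follows both }\pi(t)\pm40r(1,\theta)\text{ and }y_t\pm40r(1,\theta)\text{ within }r/2.
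\end{equation}
For $t$ in a kept straight $J$, put $\bar t=w\lfloor t/w\rfloor$, and let $A_r(t)$ be the average of
\[
    r^{-1}c_{B_z}(\pi[\bar t-50r,\bar t+50r])\qquad\text{over }z\in Q(\pi(s),3m).
\]
For other $t$, put $A_r(t)=0$.
A given edge is counted for at most a $Cr/m$ fraction of the times in $J$.
So the average of $A_r$ over $J$ is at most $CZ(J)/m$, and
\begin{equation}\label{Ar}
    \int A_r\,d\mu\leq C\delta.
\end{equation}

\medskip\noindent\textbf{Step 2: cheap paths near typical points.}
For lattice points with $\|z-y\|\leq m$, define
\[
    \chi_\theta(z,y)=\sum_r\frac1r\min\bigl\{c_{B_z}(P):P\text{ follows }y\pm40r(1,\theta)\text{ within }r/2\bigr\}.
\]
Let $v$ be uniform in $Q(0,m)$ and independent of everything else.
If $t$ lies in a kept straight $J$, then $Q(y_t,m)$ is a fixed proportion of $Q(\pi(s),3m)$.
So~\eqref{follows} gives $\E_v\chi_\theta(y_t+v,y_t)\leq C\sum_rA_r(t)$.
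By~\eqref{Ar}, the integral of this over such $t$ is at most $C\delta\log K$.

For fixed $v$ and $u$, the set $\{y:\chi_\theta(y+v,y)>u\}$ is local.
Apply the second part of Lemma~\ref{shadow} to it, remove the non-straight times, and average over $v$.
For all $u\geq0$ we obtain
\[
    \PP\bigl(\chi_\theta(v,0)>u\bigr)\leq C\,\E_v\,\mu\bigl(\chi_\theta(y_t+v,y_t)>u,\ J_t\text{ kept and straight}\bigr)+\zeta,
\]
where $\zeta=C\varphi+C_K\xi_m$.
Let $u_\theta$ be the threshold given by Observation~\ref{truncate}.
Call a pair $(z,y)$ \emph{bad} if $\chi_\theta(z,y)>u_\theta$ for some $\theta$, and define two stationary fields by
\[
    b(y)=\PP_v\bigl((y+v,y)\text{ is bad}\bigr),\qquad f(y)=\E_v\sum_\theta\min\{\chi_\theta(y+v,y),u_\theta\}.
\]
Then $\E b(0)\leq4\zeta$ and $\E f(0)\leq C\delta\log K$.
Let $b_r(y)$ and $f_r(y)$ be their averages over $Q(y,40r)$.
Call $y$ a \emph{hole} if $\max_rb_r(y)>c_1$, where $c_1$ is a small constant, independent of $K$, chosen in Step~3.
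The set of holes is local, and Wiener's inequality gives
\begin{equation}\label{holes}
    \PP(0\text{ is a hole})\leq C\zeta.
\end{equation}

\medskip\noindent\textbf{Step 3: new potentials.}
For a given $r$, let $B'_{z'}$ be a potential attaining $\tau_r(z')$, chosen by a translation-invariant rule from the weights in $Q(z',50r)$.
Let $Z'$ be the resulting analogue of $Z$ at scale $r$.
Suppose that $J'=[s',s'+r)$ is an $r$-interval inside a kept straight $J$, and that at least one $y_t$ with $t\in J'$ is not a hole.
We claim that
\begin{equation}\label{newcost}
    Z'(J')\leq Cr\bigl(A_r(t)+f_r(y_t)\bigr)\qquad\text{for every }t\in J'.
\end{equation}

Put $x=\pi(s')$ and $P=\pi[s'-40r,s'+40r]$.
Note that $Q(x,35r)\subseteq Q(y_t,40r)$ for all $t\in J'$, and fix one such $t$.
Choose $z\in Q(x,m/2)$ and $y\in Q(x,35r)$ independently and uniformly.
Then $z-y\in Q(0,m)$, and each box here is a fixed proportion of the box used in the corresponding average above.
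Hence
\begin{itemize}
\item the probability that $(z,y)$ is bad is at most $Cc_1$;
\item the mean of $\sum_\theta\min\{\chi_\theta(z,y),u_\theta\}$ is at most $Cf_r(y_t)$;
\item the mean of $c_{B_z}(P)$ is at most $CrA_r(t)$.
\end{itemize}
By Markov's inequality, we can fix $z$ so that all three bounds hold with $4C$ in place of $C$.
If $c_1$ is small enough, then in any ball of radius $r/2$ centered within $34r$ of $x$, at least half of the lattice points $y$ form a pair with $z$ that is not bad.
One of those has $\sum_\theta\chi_\theta(z,y)\leq Cf_r(y_t)$.

Now let $z'\in Q(x,3r)$, and apply this to the balls centered at $z'+r\pt{0,i}$ and $z'+r\pt{i,0}$ for $i\in\{\pm10,\pm30\}$.
We obtain a frame $F$ at $(z',r)$ with
\begin{equation}\label{newframe}
    \tau_r(z')\leq c_{B_z}(F)\leq Crf_r(y_t).
\end{equation}
By~\eqref{follows}, Lemma~\ref{compare} applies at $(z',r)$ to $P$, the pair $(B_z,F)$, and $B'_{z'}$ with its optimal frame.
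Since $|s'-z'_1|\leq6r$, the part $P_0$ contains $\pi[s'-r,s'+2r]$.
This proves~\eqref{newcost}.

The construction of $F$ does not need the highway.
Running it with $x=z'=0$ shows that $\tau_r(0)\leq Crf_r(0)$ unless $0$ is a hole.
Together with~\eqref{holes} and Markov's inequality, this proves the fourth part for every $r$.

\medskip\noindent\textbf{Step 4: choosing the scale.}
For each highway let $S=\{t:y_t\text{ is a hole}\}$.
By~\eqref{holes} and the first part of Lemma~\ref{shadow}, $\mu(t\in S)\leq C\varphi+C_K\xi_m$.
Partition $S$ into maximal dyadic intervals, and let $\mathcal S_r$ consist of those of length at least $r$.
For each $t$,
\[
    \sum_r\ \sum_{J\in\mathcal S_r:\ t\in J}\frac r{|J|}\leq2\cdot\mathbf 1[t\in S].
\]
There are at least $\frac13\log_2K$ values of $r$.
We may therefore fix a deterministic $r$ with
\begin{equation}\label{pigeon}
    \sum_\theta\int\sum_{J\in\mathcal S_r:\ t\in J}\frac r{|J|}\,d\mu\leq\frac{C\varphi}{\log K}+C_K\xi_m.
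\end{equation}
The sets $\{y:f_r(y)>u\}$ are local.
So the first part of Lemma~\ref{shadow} and Observation~\ref{truncate} give, for each highway, a threshold $u'$ with
\begin{equation}\label{fr}
    \mu\bigl(f_r(y_t)>u'\bigr)\leq C_K\xi_m\qquad\text{and}\qquad\int\min\{f_r(y_t),u'\}\,d\mu\leq C\delta\log K.
\end{equation}

Add to the discard family the members of $\mathcal S_r$, the non-straight $m$-intervals, and the $r$-intervals on which $f_r(y_t)>u'$ somewhere.
The last two kinds have total measure at most $C_K\xi_m$, because $y_t$ is constant on $w$-intervals.
This proves the third part.

Since $j(r)\leq j(m)+1$, passing from $\mu$ to $\mu_{j(r)}$ at most doubles any non-negative integral.
By~\eqref{pigeon}, the new fragmentation is at most
\[
    \bigl(2K^{-1/3}+C/\log K\bigr)\varphi+C_K\xi_m.
\]
An $r$-interval that is still kept is not contained in $S$, so~\eqref{newcost} applies to it.
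By~\eqref{Ar} and~\eqref{fr}, the new cost rate is at most $C\delta\log K$.
As $m/r\geq K^{1/3}$, the first two parts hold once $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}]
Fix $K$ as in Lemma~\ref{step}.
Start at scale $m=\ell_1$ with empty discard families.
Let $B_z(x)$ be the maximum of $\lambda(u-z)+\wt(P)$ over all $u$ and all paths $P\subseteq Q(z,50m)$ from $u$ to $x$.
This is a potential.
On $\cG$, for all $z$ within $3m$ of a highway,
\[
    \lambda(x-z)\leq B_z(x)\leq\lambda(x-z)+CN^{2/3}.
\]
By~\eqref{heavy}, the initial cost rate is at most $CN^{2/3}/\ell_1=N^{-1/3+o(1)}$.

Apply Lemma~\ref{step} repeatedly.
By its second part and~\eqref{summable}, the fragmentations of all states produced so far have sum $o(1)$.
Intervals discarded in the step from scale $m$ have length at least $\ell_{j(m)+3}$.
So the third parts of Lemmas~\ref{biased} and~\ref{step} show that the discarded times always have measure $o(1)$ under the current measure.
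We can therefore continue until we first reach a scale $r<N^{1/5}$, and then $r\geq N^{1/5}/K$.
Throughout, the cost rate is at most $N^{1/100-1/3+o(1)}=o(1/r)$.
The fourth part of the last application gives $\PP(\tau_r(0)\geq1)=o(1)$.
\end{proof}

\section{Breaking the ties}\label{sec:end}

We now show that the conclusion of Theorem~\ref{tight} is impossible.
It implies that the effect of overwriting a short stretch of $X$ hardly depends on $Y$.
But copying in the stretch of $Y$ with which it is aligned is often profitable, whereas a random word almost never is.

Let $m\to\infty$ along the sequence in Theorem~\ref{tight}.
Choose lattice points $u,x^-,x^+,v$ within $O(1)$ of
\[
    m\pt{-13,-13},\qquad m\pt{-8,-8},\qquad m\pt{8,8},\qquad m\pt{13,13},
\]
with first coordinates exactly $-26m,-16m,16m,26m$.
Put $d=(0,\lfloor(\beta-\alpha)m\rfloor)$, so that $\|d\|\leq m$.

By Lemma~\ref{shape}, with probability $1-o(1)$ we have $L(x,y)=g(y-x)+o(m)$ uniformly over $x\leq y$ in $[-100km,100km]^2$.
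Suppose that $y-x$ lies in the cone $\{\pt{a,b}:a,b\geq0\}$ and that $z$ is on a geodesic from $x$ to $y$.
Then $(\lambda-g)(z-x)+(\lambda-g)(y-z)=o(m)$, and so
\begin{equation}\label{confined}
    z-x\text{ and }y-z\text{ lie within }o(m)\text{ of the cone.}
\end{equation}

\subsection{The response to a change of letters}

\begin{lemma}\label{response}
For every fixed integer $j\geq1$, the difference $L(u,v)-L(u+jd,v+jd)$ agrees, with probability $1-o(1)$, with a function of the letters that does not involve any $X_i$ with $-16m<i\leq16m$.
\end{lemma}
\begin{proof}
By translation invariance and telescoping, it suffices to take $j=1$.
Assume~\eqref{confined}, and assume that there is a frame at $(0,m)$ of cost less than $1$ for some potential.
As weights are integers, a path made of edges of this frame is at least as heavy as any path in $Q(0,50m)$ with the same endpoints.

Choose a common vertex of each pair $V_i,H_{i'}$.
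Let $o$ and $o'$ be those near $m\pt{-10,-10}$ and $m\pt{10,10}$.
The frame has three cells along its diagonal: a lower cell ending at $o$, a middle cell from $o$ to $o'$, and an upper cell starting at $o'$.
The boundary of each cell consists of two directed paths from its first corner to its last.
Each side stays within $m$ of its line.
Hence these three boundaries wind around $\{u,u+d\}$, $\{x^-,x^+\}$ and $\{v,v+d\}$ respectively, and around none of the other listed points.

Take a geodesic from $u^*\in\{u,u+d\}$ to $v^*\in\{x^-,v\}$.
By~\eqref{confined} it stays in $Q(0,50m)$.
It meets the boundary of the lower cell at a vertex $y$, and the boundary of the cell of $v^*$ at a vertex $y'$.
The frame contains a directed path from $y$ to $y'$ through $o$.
In particular $y\leq y'$, and we may substitute this path for the portion of the geodesic from $y$ to $y'$.
Hence $L(u^*,v^*)=L(u^*,o)+L(o,v^*)$ for all four choices, which gives
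\[
    L(u,v)-L(u+d,v)=L(u,x^-)-L(u+d,x^-).
\]
The same argument with $o'$, for geodesics from $\{u+d,x^+\}$ to $\{v,v+d\}$, gives
\[
    L(u+d,v)-L(u+d,v+d)=L(x^+,v)-L(x^+,v+d).
\]
Add the two identities. The right-hand sides do not involve the letters in question.
\end{proof}

Let $h$ be a large power of two, fixed before $m\to\infty$.
Put $n=32m/h$ and $t_i=-16m+ih$.
For $0\leq i<n$, \emph{window $i$} consists of the positions $t_i+1,\dots,t_{i+1}$ of $X$.
For $U\in\Sigma^h$, let $G(i,U)$ be the change in $L(u,v)$ when window $i$ is overwritten by $U$.
Fix a geodesic from $u$ to $v$, choose vertices $(t_i,j_i)$ on it for $0\leq i\leq n$, and let $U_i=Y_{j_i+1}\cdots Y_{j_i+h}$.

\begin{lemma}\label{profit}
There is $\varepsilon\in(0,1)$ such that for every large $h$, with probability $1-o(1)$, at least $\varepsilon n$ windows satisfy both $G(i,U_i)\geq\varepsilon h$ and $j_{i+1}-j_i\geq\varepsilon h$.
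\end{lemma}
\begin{proof}
Put $\rho_i=(j_{i+1}-j_i)/h$, let $\bar\rho$ be the average of the $\rho_i$, and let $L_i=L((t_i,j_i),(t_{i+1},j_{i+1}))$.
Changing the geodesic only within window $i$ shows that
\[
    G(i,U_i)\geq G_i:=h\min\{1,\rho_i\}-L_i.
\]
Since $0\leq G_i\leq\min\{h,j_{i+1}-j_i\}$, it suffices to prove $\sum_iG_i\geq2\varepsilon nh$.

Write $(t_n,j_n)-(t_0,j_0)=\pt{a,b}$.
Then $a+b=32m$, and~\eqref{confined} gives $a,b\leq26m+o(m)$.
So $\bar\rho$ lies in a fixed compact subinterval of $(\alpha,\beta)$.
Let $\psi$ be the affine function that agrees with $\min\{1,\rho\}$ at $\alpha$ and $\beta$.
On $[\alpha,\beta]$ the function $\psi-\gamma$ is affine and non-negative, and by~\eqref{slack} it is not identically zero.
Choose $\varepsilon$ so that it is at least $5\varepsilon$ on that compact subinterval.

By concavity, $\min\{1,\rho\}\geq\psi(\rho)$ on $[\alpha,\beta]$.
Outside any neighborhood of this interval, $D$ is at least a constant multiple of the distance to the interval.
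Hence
\[
    \min\{1,\rho\}\geq\psi(\rho)-\varepsilon-CD(\rho)\qquad\text{for all }\rho\geq0.
\]
Now $\sum_iL_i=nh\gamma(\bar\rho)+o(m)=h\sum_i\lambda(1,\rho_i)+o(m)$.
The first part of Lemma~\ref{shape}, with $H=2kh$, gives $\sum_iL_i\leq h\sum_i\gamma(\rho_i)+Cn\sqrt{h\log h}$.
So the average of $D(\rho_i)$ is at most $C\sqrt{(\log h)/h}+o(1)$.
Altogether, for large $h$,
\[
    \frac1{nh}\sum_iG_i\geq\psi(\bar\rho)-\gamma(\bar\rho)-\varepsilon-C\sqrt{(\log h)/h}-o(1)\geq2\varepsilon.\qedhere
\]
\end{proof}

\subsection{Strict concavity}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The statement about $\rho\notin[1/k,k]$ is in Lemma~\ref{ends}, so it remains to contradict the standing assumption.
With $\varepsilon$ from Lemma~\ref{profit}, define
\[
    \cA_i=\bigl\{U\in\Sigma^h:\PP\bigl(G(i,U)\geq\varepsilon h\mid X\bigr)\geq1/2\bigr\}.
\]
This set depends only on $X$.
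Let $U\sim\nu^h$ be independent of the words.

\emph{The sets $\cA_i$ are small.}
Given all letters outside window $i$, the variable $G(i,U)$ has mean zero.
It is a function of $2h$ independent letters, each of which can change it by at most $1$.
By McDiarmid's inequality,
\[
    \E\,\nu^h(\cA_i)\leq2\,\PP\bigl(G(i,U)\geq\varepsilon h\bigr)\leq2e^{-\varepsilon^2h}.
\]
Call window $i$ \emph{light} if $\nu^h(\cA_i)\leq e^{-\varepsilon^2h/2}$.
For large $h$, Markov's inequality shows that with probability at least $3/4$, all but $\varepsilon n/4$ windows are light.

\emph{The sets $\cA_i$ contain the profitable words.}
Fix $j$ so large that $L(u,v)$ and $L(u+jd,v+jd)$ involve disjoint letters of $Y$.
Let $G'(i,U)$ be the change in $L(u+jd,v+jd)$ when window $i$ is overwritten by $U$.
Overwriting by the random word $U$ preserves the law of the words, so Lemma~\ref{response} applies both before and after.
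Thus $\PP(G(i,U)\neq G'(i,U))=o(1)$, uniformly in $i$.
Given $X$ and $U$, these two variables are independent and identically distributed.
Therefore
\[
    \PP\bigl(G(i,U)\geq\varepsilon h\text{ and }U\notin\cA_i\bigr)\leq2\,\PP\bigl(G(i,U)\neq G'(i,U)\bigr)=o(1).
\]
Each word of $\Sigma^h$ has a fixed positive probability.
So the probability that \emph{some} word outside $\cA_i$ gains at least $\varepsilon h$ in window $i$ is also $o(1)$.
With probability $1-o(1)$, this happens for at most $\varepsilon n/4$ windows.

\emph{The contradiction.}
By these two facts and Lemma~\ref{profit}, with probability at least $1/2$ there are at least $\varepsilon n/2$ light windows with $U_i\in\cA_i$ and $j_{i+1}-j_i\geq\varepsilon h$.
Keep every $\lceil1/\varepsilon\rceil$th one.
This leaves at least $\varepsilon^2n/4$ light windows whose words $U_i\in\cA_i$ occupy disjoint positions of $Y$.

Now condition on $X$.
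There are at most $h^{Cn}$ choices for the sequence $(j_i)$ and the set of retained windows.
For each choice, the required factors of $Y$ are independent, and they all lie in their sets $\cA_i$ with probability at most $e^{-\varepsilon^4hn/8}$.
Hence $1/2\leq h^{Cn}e^{-\varepsilon^4hn/8}$, which is false when $h$ is large and $m\to\infty$.
\end{proof}

\subsection{Alignments and frogs}

\begin{proof}[Proof of Corollary~\ref{diagonal}]
Let $\lambda\geq g$ be a linear functional with $\lambda(1,\rho)=\gamma(\rho)$.
By Theorem~\ref{main}, $\lambda-g$ vanishes in the quadrant only on the ray through $(1,\rho)$.
Put $v=(n,\lfloor\rho n\rfloor)$.
By compactness, there is $\kappa>0$ such that for large $n$, every $0\leq x\leq v$ with $|x_2-\rho x_1|>\varepsilon n$ satisfies
\[
    \E\bigl[L(0,x)+L(x,v)\bigr]\leq g(x)+g(v-x)\leq\lambda(v)-2\kappa n\leq\E L(0,v)-\kappa n.
\]
By McDiarmid's inequality, such an $x$ lies on a geodesic with probability $e^{-\Omega(n)}$.
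There are only $O(n^2)$ choices of $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nogaps}]
Let $W$ be uniform in $\Sigma^\ell$; it is irreducible with probability $1-o(1)$.
Call a word $R\in\Sigma^\ell$ \emph{regular} if, for every contiguous factor of $R$ and every contiguous factor of $W$, their $\LCS$ is within $(2\ell)^{2/3}$ of the value of $g$ at their lengths.
Let $\eta(W)$ be the proportion of irregular words.
By Lemma~\ref{shape}, $\eta(W)\to0$ in probability.

Split $X_1\cdots X_n$ into blocks of length $\ell$, and split $W^{(\lfloor\rho n\rfloor)}$ into its periods.
This cuts any alignment path into $O(n/\ell)$ pieces, each pairing a factor of one block with a factor of $W$.
An irregular block contributes at most $\ell$ to the weight, and at most $\ell$ to the sum of the values of $g$.
Using the superadditivity of $g$ for an upper bound, and cut points along the straight line for a lower bound, we get
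\[
    |\gamma_W(\rho)-\gamma(\rho)|\leq O(\ell^{-1/3})+\eta(W)
\]
for each fixed $\rho$.
So $2\gamma_W(\frac{a+b}2)-\gamma_W(a)-\gamma_W(b)$ converges in probability to a constant, which is positive by Theorem~\ref{main}.
In the formula of Theorem~\ref{frogs}, a frog contributes to this expression only if its speed lies in $(a,b)$, and then it contributes at most $(b-a)/(2\ell)$.
\end{proof}

\end{document}
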